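# Exact Computational Thresholds for Bayesian Regression with Independent Priors

Claude

*Autonomous unpublished manuscript*

**Abstract.** Many priors used in regression are not log-concave, and it is generally unknown when their posteriors can be sampled efficiently. We answer this question for every independent, identically distributed prior, in terms of bounds $a<b$ on the curvature of the negative log-likelihood. For Gaussian likelihoods, sampling and marginal likelihood estimation take polynomial time when $(b-a)v(b)\le1$, where $v(b)$ is the largest posterior variance in the associated normal means problem. Otherwise both tasks are NP-hard, even with very large errors. For general smooth log-concave likelihoods, the threshold is instead a Brascamp–Lieb inequality for a single coefficient, and beyond it exponentially many likelihood evaluations are necessary. Consequently, unless NP = RP, linear regression is tractable at all curvature bounds exactly when the prior is log-concave. This remains true for responses simulated from the regression model. We give explicit thresholds for spin priors and spike-and-slab priors.

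## 1. Introduction

Bayesian regression commonly combines a log-concave likelihood with independent priors on the coefficients. If the priors are log-concave, so is the posterior, and polynomial-time samplers are available (Lovász and Vempala, 2007). Priors expressing sparsity, heavy tails or discreteness lack this property. Examples include the spike-and-slab (Mitchell and Beauchamp, 1988) and the horseshoe (Carvalho et al., 2010). When a sampler mixes slowly under such a prior, one would like to know whether any other algorithm could do better.

Two kinds of sufficient condition are known. The first applies to Gaussian likelihoods. Bauerschmidt and Bodineau (2019) introduce an auxiliary Gaussian vector that makes the coordinates conditionally independent, and show that its law is log-concave under a spectral condition. Montanari and Wu (2024) use this decomposition for sparse regression, and Bruna and Han (2024) develop a related condition for general priors. The second kind applies to non-quadratic interactions and derives a Poincaré inequality from spectral gaps of single-coordinate conditional laws (Helffer and Sjöstrand, 1994; Ledoux, 2001).

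Less is known about necessity. Gupta et al. (2024) construct a dependent prior with cryptographically hard posteriors. For the uniform prior on $\{-1,1\}$, the posterior is an Ising model. It can be sampled efficiently when the spectrum of its interaction matrix has width less than one (Eldan et al., 2022). Kunisky (2024) gave evidence that this width is optimal, and Galanis et al. (2024) proved NP-hardness beyond it.

To our knowledge, three questions have remained open. Is the spectral condition necessary for priors other than the two-point prior? What is the exact condition when the likelihood is not Gaussian? Does hardness persist when the responses come from the regression model?

We answer the first question affirmatively for every prior on scalars or on vectors of fixed dimension, with no assumption on densities, symmetry or tails. For the second, we give a necessary and sufficient condition involving a single coefficient. The corresponding lower bound needs no complexity assumption. For the third, we show that every prior that is not log-concave is hard on simulated responses at some finite condition number.

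Our samplers adapt known constructions. The main contribution is the matching lower bounds, which all come from one argument. If integrating out a single coefficient can destroy convexity, then many copies of that coefficient can store a bit, and these bits can be coupled within the curvature bounds. Table 1 places the results among earlier work.

| | This article | Gaussian decomposition | Single-coordinate spectral gaps | Ising thresholds |
|---|:-:|:-:|:-:|:-:|
| Priors beyond two points | ✓ | ✓ | ✓ | ✗ |
| Non-Gaussian likelihoods | ✓ | ✗ | ✓ | ✗ |
| Matching computational lower bound | ✓ | ✗ | ✗ | ✓ |

**Table 1. Scope of the results.** The last three columns refer to the three groups of results discussed above.

Section 2 defines the two conditions and gives the samplers. Section 3 states the lower bounds, Section 4 applies them, and Section 5 discusses limitations. Proofs are in the Web Appendices.

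### Notation

We write $|\cdot|$ for the Euclidean norm, $\|\cdot\|$ for the operator norm, and $\preceq$ for the positive semidefinite order. The symbol $\xi$ denotes a standard Gaussian vector. The prior $\pi$, the block dimension $q$ and the bounds $0<a<b$ are fixed, and $\beta=b-a$. Constants $C$ may depend on these quantities and may change between occurrences.

## 2. Methods

### 2.1 Regression Posteriors with Independent Priors

Let $\pi$ be any Borel probability measure on $\mathbb R^q$, and give $x=(x_1,\dots,x_n)$ the prior $\pi^{\otimes n}$. A negative log-likelihood $f$ determines the posterior and the marginal likelihood
$$
\mu(dx)=\frac{e^{-f(x)}}{Z(f)}\,\pi^{\otimes n}(dx),\qquad Z(f)=\int e^{-f}\,d\pi^{\otimes n}.
$$
Let $\mathcal F_n$ be the class of $C^2$ functions with $aI\preceq\nabla^2f\preceq bI$, and let $\mathcal Q_n$ consist of its quadratic members. The linear model $y\sim N(Xx,I)$ gives $f\in\mathcal Q_n$ when the eigenvalues of $X^TX$ lie in $[a,b]$.

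It is convenient to move the lower curvature bound into the prior. Put
$$
g(x)=f(x)-\frac a2|x|^2,\qquad \nu(dt)=\kappa^{-1}e^{-a|t|^2/2}\pi(dt),
$$
where $\kappa$ makes $\nu$ a probability measure. Then $0\preceq\nabla^2g\preceq\beta I$, and the posterior is $\mu_g\propto e^{-g}\nu^{\otimes n}$.

The posteriors in the normal means problem with precision $b$ are
$$
\pi_{b,h}(dt)\propto e^{-b|t|^2/2+h^Tt}\,\pi(dt),\qquad h\in\mathbb R^q .
$$
Write $\Sigma_b(h)$ for their covariance matrices, and define
$$
v(b)=\sup_h\|\Sigma_b(h)\|,\qquad \bar v(b)=\sup_h\big\|E\,\Sigma_b(h+\sqrt b\,\xi)\big\|\le v(b).
$$
Our two conditions concern a single block of coefficients.

**Condition V.** $(b-a)\,v(b)\le1$.

**Condition B.** Let $\phi\in C^2(\mathbb R^q)$ satisfy $\delta I\preceq\nabla^2\phi\preceq\beta I$ for some $\delta>0$, and let $G\in C^1(\mathbb R^q)$ have bounded gradient. For every such pair, under the law proportional to $e^{-\phi}\nu$,
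$$
\operatorname{Var}G\le E\big[\nabla G^T(\nabla^2\phi)^{-1}\nabla G\big].\tag{1}
$$

When $\nu$ is log-concave, (1) follows from the inequality of Brascamp and Lieb (1976). Condition V is the special case of (1) in which $\nabla^2\phi=\beta I$ and $G$ is linear.

### 2.2 Posterior Computation Below the Thresholds

Our upper bounds count real arithmetic operations, evaluations of $f$ and $\nabla f$, Gaussian and uniform draws, and draws from the $q$-dimensional laws $\pi_{b',h}$ with $b'>0$. The constant $\kappa$ is treated as known. Put $R=n+|\nabla f(0)|^2$.

**Theorem 1.** *Suppose that Condition V holds and $f\in\mathcal Q_n$, or that Condition B holds and $f\in\mathcal F_n$. Let $0<\varepsilon<1/2$. In time polynomial in $R$ and $1/\varepsilon$, one can sample within total variation distance $\varepsilon$ of the posterior, and estimate $\log Z(f)$ within $\varepsilon$ with probability at least $0.9$.*

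The proof is in Web Appendix A. To include the boundary of each condition, we replace $g$ by
$$
g_\alpha=(1-\alpha)g+\alpha\beta|x|^2/2,
$$
where $\alpha$ is a small multiple of $\varepsilon/R$. Both cases then use Algorithm 1.

**Algorithm 1. Two-block Gibbs sampler.**

1. Draw $x$ from the product law proportional to $\exp\{-\nabla g_\alpha(0)^Tx-\beta|x|^2/2\}\,\nu^{\otimes n}$.
2. Draw an auxiliary Gaussian vector $u$ given $x$, as specified below.
3. Draw $x$ from its conditional law given $u$, under the joint law whose $x$-marginal is $\mu_{g_\alpha}$.
4. Repeat steps 2 and 3 polynomially many times, and return $x$.

#### 2.2.1 Gaussian likelihoods

Factor $\beta I-\nabla^2g_\alpha=D^TD$ and take $u=Dx+\xi$. The blocks of $x$ are then independent given $u$. This is the decomposition of Bauerschmidt and Bodineau (2019), and this half of Theorem 1 is essentially known.

#### 2.2.2 Log-concave likelihoods

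Take $u=x+\sqrt\tau\,\xi$ with $\tau$ small, and carry out step 3 by rejection from a product proposal. This is the proximal sampler (Lee et al., 2021; Chen et al., 2022). It converges because Condition B lets us integrate out the blocks one at a time while preserving convexity.

## 3. Lower Bounds

Call an algorithm a *$c$-weak sampler* if its output $\hat x$ can be coupled with a posterior draw $x$ so that
$$
P\big(|\hat x-x|\le c\sqrt n\big)\ge1/2.\tag{2}
$$
Any sampler with total variation error at most $1/2$ qualifies, even after its output is rounded to a sufficiently fine fixed grid.

**Theorem 2.** *Assume $\mathrm{NP}\ne\mathrm{RP}$.*

*(i) If Condition V fails, there is $c>0$ with the following property. On the inputs $f\in\mathcal Q_n$ with rational coefficients and $|\nabla f(0)|\le\sqrt n/c$, no randomized polynomial-time algorithm is a $c$-weak sampler. Nor does any such algorithm estimate $\log Z(f)$ within $cn$ with probability $2/3$.*

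*(ii) If $(b-a)\bar v(b)>1$, weak sampling remains hard for simulated responses $y\sim N(Xx^*,I)$. Here $X^TX$ is rational with spectrum in $[a,b]$, $|x^*|\le\sqrt n/c$, and the probability in (2) includes the randomness of $y$. The algorithm receives $X^TX$ and may read polynomially many digits of $X^Ty$.*

For general likelihoods, a *query* at $x$ returns the germ of $f$ at $x$, which includes its value and its derivatives.

**Theorem 3.** *If Condition B fails, there is $c>0$ such that the following holds for infinitely many $n$. On the inputs $f\in\mathcal F_n$ with $|\nabla f(0)|\le\sqrt n/c$, every $c$-weak sampler needs at least $e^{cn}$ queries in the worst case. So does every algorithm that estimates $\log Z(f)$ within $cn$ with probability $2/3$.*

Thus Conditions V and B are the exact thresholds for $\mathcal Q_n$ and $\mathcal F_n$. Letting $a$ and $b$ vary gives a dichotomy for the prior.

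**Corollary 4.** *If $\pi$ is log-concave, Condition B holds for all $0<a<b$. Otherwise there are $0<a<b$ with $(b-a)\bar v(b)>1$, so both parts of Theorem 2 apply.*

To prove the lower bounds, we divide the coefficients into groups and attach one scalar to each group. The likelihood is obtained by minimizing a jointly convex function over these scalars, which guarantees the curvature bounds. Integrating out the coefficients instead leaves each scalar in a potential with two wells. A weak coupling between the scalars then encodes a maximum cut problem or hides a sign vector.

The use of two-phase gadgets to encode cuts follows Sly (2010) and Galanis et al. (2024). Web Appendix B gives our construction, and Web Appendices C–E prove the three statements.

## 4. Application to Two Classes of Priors

### 4.1 Spin and categorical priors

For the uniform prior on $\{-1,1\}$, we have $\Sigma_b(h)=\operatorname{sech}^2h$. The threshold is $b-a=1$, which recovers the Ising result.

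For the uniform prior on the $q\ge2$ standard basis vectors, every unit linear functional has range at most $\sqrt2$ and hence variance at most $1/2$. Tilts concentrating on two categories approach this bound, so the threshold is $b-a=2$.

For the uniform prior on the unit sphere in $\mathbb R^q$, we have $v(b)=1/q$ (Dyson et al., 1978). The threshold is $b-a=q$, so the constant of Bauerschmidt and Bodineau (2019) is computationally optimal over $\mathcal Q_n$.

Non-Gaussian likelihoods behave differently. Suppose the support of $\pi$ is the union of two nonempty sets at positive distance. Choose $G$ equal to $0$ near one and to $1$ near the other. The right side of (1) vanishes and the left side does not. Sampling over $\mathcal F_n$ therefore needs exponentially many queries however close $b/a$ is to one.

### 4.2 Shrinkage and continuous priors

Let $\pi=(1-w)\delta_0+wN(0,\sigma^2)$, and put
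$$
s=(b+\sigma^{-2})^{-1},\qquad L=\log\frac{(1-w)\sigma}{w\sqrt s}.
$$
Then $\pi_{b,h}=(1-p)\delta_0+pN(sh,s)$ with $\operatorname{logit}p=sh^2/2-L$. Hence
$$
v(b)=s\sup_{\operatorname{logit}p\,\ge\,-L}\big\{p+2p(1-p)(L+\operatorname{logit}p)\big\}.
$$
As $w\to0$, this equals $s\{L/2+O(1)\}$. The largest tractable spectral width is therefore asymptotic to $2(b+\sigma^{-2})/\log(1/w)$.

For the horseshoe and Student priors, $\pi*N(0,1/b)$ has heavy tails and so is not log-concave. The second derivative of its negative log-density at $t$ is $b-b^2\Sigma_b(bt)$, which gives $bv(b)>1$. At every $b$, these priors are thus hard on the nonempty range $0<a<b-1/v(b)$ and tractable for larger $a$.

Condition B can also hold for very irregular densities. Suppose $\pi$ is a log-concave measure multiplied by $e^{-U}$, where $U$ has oscillation at most $\omega$. The laws in (1) then have Poincaré constant at most $e^\omega/a$ (Holley and Stroock, 1987). Condition B therefore holds whenever $b/a\le1+e^{-\omega}$.

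## 5. Discussion

For independent priors, whether a high-dimensional posterior can be computed efficiently is decided by an inequality for one block of coefficients. Gaussian likelihoods test this inequality only on linear functions, whereas general log-concave likelihoods test it on all smooth functions. In both cases a two-block Gibbs sampler works throughout the tractable region. We have not optimized its running time.

The thresholds are worst-case statements given the curvature bounds, and particular designs can be tractable well beyond them. In Theorem 2(ii), the noise is random but the design and the true coefficients are chosen by the reduction. We make no claim about coefficients drawn from the prior. For simulated responses, the range $1/v(b)<b-a\le1/\bar v(b)$ also remains open.

---

# Supplementary Materials

## Web Appendix A. Proof of Theorem 1

### A.1 Preliminary bounds

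We may assume $g(0)=0$. Let $\mathcal G$ be the set of $C^2$ functions $g$ with $g(0)=0$, $|\nabla g(0)|^2\le R$ and $0\preceq\nabla^2g\preceq\beta I$. For $g\in\mathcal G$ and $p=\nabla g(0)$,
$$
p^Tx\le g(x)\le g^+(x):=p^Tx+\beta|x|^2/2 .
$$
Jensen's inequality and completion of the square give
$$
\int e^{-g}d\nu^{\otimes n}\ge e^{-CR},\qquad
\int e^{-g+a|x|^2/4}d\nu^{\otimes n}\le\kappa^{-n}e^{|p|^2/a}\le e^{CR}.
$$
Thus $E_{\mu_g}e^{a|x|^2/4}\le e^{CR}$. Since $g^+\in\mathcal G$ as well,
$$
E_{\mu_g}|x|^4\le CR^2,\qquad \frac{d\mu_{g^+}}{d\mu_g}\le e^{CR}.\tag{3}
$$

Every $g_\alpha$ with $0\le\alpha\le1$ belongs to $\mathcal G$. For any event $A$, the derivative of $\mu_{g_\alpha}(A)$ in $\alpha$ is $-\operatorname{Cov}(1_A,\beta|x|^2/2-g)$, which has absolute value at most $CR$. Taking $\alpha=\varepsilon/(CR)$ with $C$ large therefore changes the posterior by at most $\varepsilon/4$ in total variation. Moreover,
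$$
\alpha\beta I\preceq\nabla^2g_\alpha\preceq\beta I .
$$

### A.2 Integrating out one block at a time

The next lemma adapts the induction on dimension of Brascamp and Lieb (1976).

**Lemma 1.** *Assume Condition B. Let $g\in C^2$ satisfy $\delta I\preceq\nabla^2g\preceq\beta I$ with $\delta>0$. Let $G\in C^1$, let $H$ be bounded and continuous, and suppose that everywhere*
$$
M=\begin{pmatrix}\nabla^2g&\nabla G\\ \nabla G^T&H\end{pmatrix}\succeq0 .
$$
*Then $\operatorname{Var}_{\mu_g}G\le E_{\mu_g}H$.*

*Proof.* We use induction on $n$, the case $n=0$ being trivial. The hypothesis gives $|\nabla G|^2\le\beta H$, so $\nabla G$ is bounded.

Write $x=(t,y)$ with $t\in\mathbb R^q$, and let $E_t$ denote expectation under the law proportional to $e^{-g(t,y)}\nu(dt)$. Define
$$
\tilde g(y)=-\log\int e^{-g(t,y)}\nu(dt),\qquad \tilde G=E_tG,\qquad \tilde H=E_tH-\operatorname{Var}_tG,
$$
and form $\tilde M$ from these functions as $M$ was formed from $g,G,H$. Partition $M$ so that $M_{11}=\nabla_t^2g$, and put $W=(\nabla_yg,G)$. Since $e^{-g}$ is bounded and $\nu$ has all moments, we may differentiate under the integral. This gives
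$$
\tilde M=E_tM_{22}-\operatorname{Cov}_tW .
$$
For a fixed vector $e$, the function $e^TW$ has the bounded $t$-gradient $M_{12}e$. Applying (1) with $\phi=g(\cdot,y)$ yields
$$
E_t\big[M_{22}-M_{21}M_{11}^{-1}M_{12}\big]\preceq\tilde M\preceq E_tM_{22}.
$$
The Schur complement on the left is positive semidefinite. Its $y$-block is a Schur complement of $\nabla^2g$, and so is at least $\delta I$. Hence
$$
\tilde M\succeq0,\qquad \delta I\preceq\nabla^2\tilde g\preceq\beta I,\qquad 0\le\tilde H\le\sup H .
$$
The induction hypothesis now gives
$$
\operatorname{Var}G=\operatorname{Var}\tilde G+E\operatorname{Var}_tG\le E\tilde H+E\operatorname{Var}_tG=EH.\qquad\square
$$

Taking $H=|\nabla G|^2/(\alpha\beta)$ shows that, under Condition B,
$$
\operatorname{Var}_{\mu_{g_\alpha}}G\le(\alpha\beta)^{-1}E_{\mu_{g_\alpha}}|\nabla G|^2\tag{4}
$$
for every $G\in C^1$ with bounded gradient.

### A.3 Convergence of the sampler

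Let $(V_1,V_2)$ be $(x,u)$ in either order. Suppose that every bounded measurable $F$ satisfies
$$
\operatorname{Var}E[F(V_1)\mid V_2]\le L\,E\operatorname{Var}[F(V_1)\mid V_2].\tag{5}
$$
By the law of total variance, conditional expectation then has squared norm at most $L/(1+L)$ on centered square-integrable functions. The two conditional expectation operators are adjoint, so each Gibbs sweep contracts centered functions by the factor $L/(1+L)$ (Liu et al., 1994). By (3), the total variation error is at most $\varepsilon/4$ after
$$
T=O\big((1+L)\{R+\log(1/\varepsilon)\}\big)
$$
sweeps. It remains to bound $L$ and to implement step 3.

*Gaussian likelihoods.* With $p=\nabla g_\alpha(0)$, the joint law of $(x,u)$ is proportional to
$$
\exp\{-\beta|x|^2/2+(D^Tu-p)^Tx-|u|^2/2\}\,\nu^{\otimes n}(dx)\,du .
$$
Given $u$, the blocks are independent with laws of the form $\pi_{b,h}$. Condition V gives $\operatorname{Cov}(x\mid u)\preceq I/\beta$. Since $\|D\|^2\le(1-\alpha)\beta$, the negative log-density of $u$ has Hessian
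$$
I-D\operatorname{Cov}(x\mid u)D^T\succeq\alpha I .
$$
Thus $u$ has Poincaré constant at most $1/\alpha$. By Cauchy–Schwarz,
$$
\big|\nabla_uE[F(x)\mid u]\big|^2=\big|D\operatorname{Cov}(x,F\mid u)\big|^2\le\operatorname{Var}(F\mid u).
$$
This proves (5) with $L=1/\alpha$.

*Log-concave likelihoods.* The function $G(x)=EF(x+\sqrt\tau\,\xi)$ satisfies $|\nabla G(x)|^2\le\operatorname{Var}(F\mid x)/\tau$. Hence (4) proves (5) with $L=1/(\alpha\beta\tau)$.

For step 3, propose from the product law proportional to
$$
\exp\{-\nabla g_\alpha(u)^Tx-|x-u|^2/(2\tau)\}\,\nu^{\otimes n}(dx),
$$
and accept with probability $e^{-\Delta}$, where
$$
\Delta=g_\alpha(x)-g_\alpha(u)-\nabla g_\alpha(u)^T(x-u)\in\big[0,\ \beta|x-u|^2/2\big].
$$
An accepted proposal has the required law. The expected number of proposals is $N(u)=E[e^\Delta\mid u]$, computed under the stationary joint law.

Take $\tau=1/(2\beta k)$ with $k\ge1$. At stationarity, Jensen's inequality gives
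$$
EN(u)^k\le Ee^{|\xi|^2/4}=2^{qn/2}.
$$
The density bound in (3) is preserved by every sweep. So the probability that $N(u)>e$ at some sweep is at most $Te^{CR}2^{qn/2}e^{-k}$. This is at most $\varepsilon/4$ when $k$ is a large multiple of $R+\log(1/\varepsilon)$. Allowing $O(\log(T/\varepsilon))$ proposals per sweep adds at most another $\varepsilon/4$ to the error.

### A.4 The marginal likelihood

We use the path sampling identity (Gelman and Meng, 1998):
$$
\log Z(f)=n\log\kappa-\int_0^1E_{\mu_{sg}}[g]\,ds .
$$
Each $sg$ lies in $\mathcal G$, and it is quadratic if $g$ is. By (3), $E_{\mu_{sg}}g^2\le CR^2$. Draw $s$ uniformly, draw $x\sim\mu_{sg}$, and average $g(x)$ over $N=O(R^2/\varepsilon^2)$ repetitions. By Chebyshev's inequality, the error is at most $\varepsilon$ with probability $0.95$. Using samples with total variation error $0.05/N$ lowers this probability by at most $0.05$. $\square$

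## Web Appendix B. The Double-Well Construction

Call a continuous function $\Phi:\mathbb R\to[0,\infty)$ a *double well* if it vanishes at $\pm1$, is positive outside $[-1,1]$, and satisfies $\liminf_{|s|\to\infty}\Phi(s)/s^2>0$.

**Lemma 2.** *Let $\Phi_0:\mathbb R\to\mathbb R$ be continuous, bounded below and not convex. There are $z_0\in\mathbb R$, $\ell>0$ and a quadratic polynomial $P$ with $P''=\delta>0$ such that $\Phi(s)=\Phi_0(z_0+\ell s)+P(s)$ is a double well.*

*Proof.* For small $\delta_0>0$, the function $W(z)=\Phi_0(z)+\delta_0z^2$ is not convex. Suppose that $W(z)-hz$ had a unique minimizer for every $h$. By quadratic growth, this minimizer would be continuous in $h$. It would also tend to $\pm\infty$ as $h\to\pm\infty$, and so would take every real value. Then $W$ would have a supporting line at every point and would be convex, a contradiction.

Choose $h$ with more than one minimizer. Subtract the minimum value, and map the smallest and largest minimizers affinely to $-1$ and $1$. $\square$

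### B.1 The likelihood

Let $\psi_0\in C^2(\mathbb R^q\times\mathbb R)$ be convex, with bounded Hessian and $\nabla_t^2\psi_0\preceq\beta I$. Given $z_0,\ell,P$ from Lemma 2, put
$$
\psi(t,s)=\psi_0(t,z_0+\ell s)+P(s),\qquad K=\sup\|\nabla^2\psi\|\ge\delta .
$$
Take $n=rm$, and index the blocks as $x_{ji}$ with $j\le m$ and $i\le r$. Let $\chi\in C^2(\mathbb R^m)$ satisfy $\nabla\chi(0)=0$ and $\|\nabla^2\chi\|\le4$. For $0<\lambda\le\delta/16$, define
$$
\Psi(x,s)=\sum_{j,i}\psi(x_{ji},s_j)+r\lambda\chi(s),\qquad g(x)=\min_s\Psi(x,s),\qquad f=g+\frac a2|x|^2.\tag{6}
$$
With slack at least $\delta r/4$ in the $s$-block,
$$
\nabla^2\Psi\succeq\begin{pmatrix}0&0\\0&(\delta r/2)I\end{pmatrix},\qquad \nabla_s^2\Psi\preceq2KrI.\tag{7}
$$
The minimizer $s(x)$ is therefore unique, and it is $C^1$ by the implicit function theorem. We need three consequences.

1. The Hessian of $g$ is a Schur complement of $\nabla^2\Psi$. It lies between $0$ and $\nabla_x^2\Psi\preceq\beta I$, so $f\in\mathcal F_n$.
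2. The mixed block of $\nabla^2\Psi$ has norm at most $K\sqrt r$. Hence
$$
|\hat x-x|\le c\sqrt n\quad\Longrightarrow\quad|s(\hat x)-s(x)|\le(2Kc/\delta)\sqrt m.\tag{8}
$$
3. Strong convexity gives $|s(0)|=O(\sqrt m)$. Hence $|\nabla f(0)|=|\nabla_x\Psi(0,s(0))|=O(\sqrt n)$.

### B.2 Posterior draws nearly minimize the coupling

Let $\bar s$ denote the coordinatewise projection of $s$ onto $[-1,1]^m$, and put
$$
\mathcal E(s)=-\frac1r\log\int e^{-\Psi(x,s)}\,\nu^{\otimes n}(dx).
$$

**Lemma 3.** *Fix a double well $\Phi$, constants $\delta,K>0$ and $\eta\in(0,1)$. For every sufficiently small $\lambda>0$, and then every sufficiently large $r$, the following holds for all $m$.*

*Let $\chi$ be $3$-Lipschitz in each coordinate on $[-1,1]^m$, and suppose that its minimum $\chi_*$ on this cube is attained at a vertex. Let $\Psi$ be any $C^2$ function satisfying (7) and*
$$
\Big|\mathcal E(s)-\sum_j\Phi(s_j)-\lambda\chi(\bar s)\Big|\le\lambda\sum_j\{\eta+2(s_j^2-1)_+\}.\tag{9}
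$$
*Then $g=\min_s\Psi$ satisfies*
$$
\mu_g\big\{\chi(\bar s(x))>\chi_*+10\eta m\big\}\le e^{-m},\tag{10}
$$
$$
\Big|\log\int e^{-g}d\nu^{\otimes n}+r\lambda\chi_*\Big|\le5r\lambda\eta m.\tag{11}
$$

*Proof.* Constants in this proof may depend on $\Phi,\delta,K,\eta,\lambda$, but not on $r$ or $m$.

Since $\Phi$ is a double well, $(s^2-1)_+\le\eta+C_\eta\Phi(s)$ for some $C_\eta>0$. If $\lambda\le1/(4C_\eta)$, then (9) gives
$$
\tfrac12\sum_j\Phi(s_j)-3\lambda\eta m\ \le\ \mathcal E(s)-\lambda\chi(\bar s)\ \le\ \tfrac32\sum_j\Phi(s_j)+3\lambda\eta m .
$$
Choose $0<\rho\le\eta/6$ so that $\Phi\le\lambda\eta/3$ within distance $\rho$ of $\pm1$. On the box of side $2\rho$ centered at a minimizing vertex, $\mathcal E\le\lambda\chi_*+4\lambda\eta m$. Therefore
$$
\int e^{-r\mathcal E}\,ds\ge(2\rho)^me^{-r\lambda\chi_*-4r\lambda\eta m}.\tag{12}
$$
For every $w\ge0$, the lower bound on $\mathcal E$ gives
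$$
\int_{\chi(\bar s)\ge\chi_*+wm}e^{-r\mathcal E}\,ds\le\Big(\int e^{-\Phi/2}\Big)^me^{-r\lambda\chi_*-r\lambda(w-3\eta)m}.\tag{13}
$$
Let $\mathbb P$ be the joint law proportional to $e^{-\Psi}\nu^{\otimes n}(dx)\,ds$. Taking $w=8\eta$, we obtain
$$
\mathbb P\{\chi(\bar s)\ge\chi_*+8\eta m\}\le C^me^{-r\lambda\eta m}.
$$

We now transfer this bound to $\mu_g$. By (7),
$$
\frac{\delta r}4|s-s(x)|^2\le\Psi(x,s)-g(x)\le Kr|s-s(x)|^2 .
$$
Hence $\int e^{-\Psi(x,s)}ds=e^{-g(x)}J(x)$, where
$$
C^{-m}r^{-m/2}\le J(x)\le C^mr^{-m/2}.\tag{14}
$$
In particular, $\mu_g$ has density at most $C^m$ with respect to the $x$-marginal of $\mathbb P$. The same quadratic bounds give
$$
\mathbb P\big\{|s-s(x)|>\eta\sqrt m/2\ \big|\ x\big\}\le C^me^{-r\delta\eta^2m/32}.
$$
The map $s\mapsto\chi(\bar s)$ is $3\sqrt m$-Lipschitz. The probability in (10) is therefore at most
$$
C^m\big(e^{-r\lambda\eta m}+e^{-r\delta\eta^2m/32}\big),
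$$
which is at most $e^{-m}$ for large $r$.

Finally, (12), (14) and (13) with $w=0$ bound the left side of (11) by $4r\lambda\eta m+Cm(1+\log r)$. This proves (11) for large $r$. $\square$

Combining (2), (8) and (10), every $c$-weak sampler with $c\le\delta\eta/(6K)$ satisfies
$$
P\big\{\chi(\bar s(\hat x))\le\chi_*+11\eta m\big\}\ge\tfrac12-e^{-m}.\tag{15}
$$

## Web Appendix C. Proof of Theorem 2

We use the following fact (Berman and Karpinski, 1999; Alimonti and Kann, 2000). There is $\gamma\in(0,1)$ such that, given an integer $k$ and a graph with $m$ vertices and maximum degree three, it is NP-hard to distinguish a maximum cut of at least $k$ from one of at most $k-\gamma m$. Put $\eta=\gamma/10$.

### C.1 Arbitrary responses

Since Condition V fails, $\beta\,e^T\Sigma_b(h)e>|e|^2$ for some $h,e\in\mathbb R^q$. This strict inequality is stable under small changes of the parameters. We may therefore take $h$ and $e$ rational, and shrink $[a,b]$ to have rational endpoints. Define
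$$
\psi_0(t,z)=\frac\beta2\Big|t-\frac h\beta-ze\Big|^2,\qquad \Lambda(w)=\log\int e^{-\beta|t|^2/2+w^Tt}\,\nu(dt).
$$
Then $\nabla^2\Lambda=\Sigma_b$. The function
$$
\Phi_0(z)=-\log\int e^{-\psi_0(t,z)}\nu(dt)=\frac{|h+\beta ze|^2}{2\beta}-\Lambda(h+\beta ze)
$$
is nonnegative, and $\Phi_0''(0)=\beta|e|^2-\beta^2e^T\Sigma_b(h)e<0$. Lemma 2 supplies a double well $\Phi$.

For a graph with edge set $\mathcal A$, use (6) with $\lambda$ rational and
$$
\chi(s)=\sum_{\{j,l\}\in\mathcal A}s_js_l .
$$
This function is multilinear, so its minimum on the cube is attained at a vertex, and $\chi_*=|\mathcal A|-2\,\mathrm{maxcut}$. Here $\mathcal E=\sum_j\Phi(s_j)+\lambda\chi$. The elementary bound
$$
|s_js_l-\bar s_j\bar s_l|\le\tfrac12(s_j^2-1)_++\tfrac12(s_l^2-1)_+
$$
gives $|\chi(s)-\chi(\bar s)|\le\frac32\sum_j(s_j^2-1)_+$. Thus (9) holds. Since $m+|s|^2\le\sum_j\{2+(s_j^2-1)_+\}$, it still holds if $\mathcal E$ is changed by at most
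$$
(\lambda\eta/2)(m+|s|^2).\tag{16}
$$

To make the instance rational, write $\Psi$ in the variables $z_j=z_0+\ell s_j$. The terms involving $x$ already have rational coefficients. The remainder is $r$ times a sum of vertex and edge terms, whose coefficients come from a finite list independent of the graph. Replace these by fixed nearby rationals. If they are close enough, this uses at most half of the allowance (16), and it preserves (7) and its three consequences. The function $f$ is now a rational quadratic, computable in polynomial time by Gaussian elimination.

Run a $c$-weak sampler and compute $\bar s(\hat x)$ to a sufficiently small fixed precision. By (15), for $m\ge2$, with probability at least $1/3$ we obtain a point of the cube at which $\chi\le\chi_*+12\eta m$. By multilinearity, its coordinates can be rounded to $\pm1$ one at a time without increasing $\chi$. The resulting cut is within $6\eta m<\gamma m$ of the maximum. This decides the gap problem with one-sided error, so $\mathrm{NP}=\mathrm{RP}$.

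Similarly, let $c\le\lambda\eta$, and approximate the constant $\log\kappa$ within $\lambda\eta$. By (11), an estimate of $\log Z(f)$ within $cn$ determines $\chi_*$ within $7\eta m$. It therefore determines the maximum cut within less than $\gamma m/2$. Thus $\mathrm{NP}\subseteq\mathrm{BPP}$, which implies $\mathrm{NP}=\mathrm{RP}$. $\square$

### C.2 Simulated responses

By (3) with $n=1$, the second moment of $\pi_{b,w}$ is at most $C(1+|w|^2)$, locally uniformly in $b$. In particular,
$$
|\nabla\Lambda(w)|\le C(1+|w|).\tag{17}
$$
These bounds justify continuity and differentiation under the expectations below.

As before, choose rational parameters with $\beta\,e^TE\Sigma_b(h+\sqrt b\,\xi)e>|e|^2$. Keep the form of $\psi_0$, but apply Lemma 2 to
$$
\Phi_0(z)=\frac{|h+\beta ze|^2}{2\beta}-E\Lambda(h+\beta ze+\sqrt b\,\xi).
$$
This function satisfies $\Phi_0''(0)<0$. It is bounded below because $\Lambda(w)\le|w|^2/(2\beta)$.

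Construct the rational quadratic $f$ as in C.1. Let $Q$ be its Hessian and $x^*$ its minimizer, so that $|x^*|\le|\nabla f(0)|/a=O(\sqrt n)$. If $X^TX=Q$ and $y\sim N(Xx^*,I)$, the negative log-likelihood is, up to a constant,
$$
f(x)-\zeta^Tx,\qquad \zeta=X^Ty-Qx^*\sim N(0,Q).
$$
This amounts to replacing $\Psi$ by $\Psi-\zeta^Tx$, which changes neither (7) nor $s(x)$. It remains to check (9).

The matrix $bI-Q$ has rank at most $m$, by the Schur complement formula. Writing $\zeta=Q^{1/2}\xi$, we get $E|\zeta-\sqrt b\,\xi|^2\le bm$. Let $W_j$ be the quadratic Wasserstein distance between the empirical law of $\zeta_{j1},\dots,\zeta_{jr}$ and $N(0,bI_q)$. Empirical laws of independent Gaussian samples converge in mean square in this distance. The triangle inequality therefore gives
$$
\frac1m\sum_jEW_j^2\le o(1)+\frac{2b}r\qquad(r\to\infty),
$$
uniformly in the graph. For any $\tau\in(0,1)$ and large $r$, Markov's inequality gives $\sum_jW_j^2\le\tau^2m$ with probability at least $0.99$.

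Put $w_j=h+\beta z_je$. On this event, (17) and Cauchy–Schwarz give, for all $s$ simultaneously,
$$
\sum_j\Big|\frac1r\sum_i\Lambda(w_j+\zeta_{ji})-E\Lambda(w_j+\sqrt b\,\xi)\Big|
\le C\sum_jW_j(1+|s_j|+W_j)\le C\tau(m+|s|^2).
$$
Apart from the rational rounding, the left side bounds $|\mathcal E-\sum_j\Phi(s_j)-\lambda\chi|$. For small $\tau$, it fits in the unused half of (16).

Lemma 3 thus applies conditionally on $\zeta$, and (15) holds with its right side reduced by $0.01$. The vector $\zeta$ can be simulated to polynomially many digits in polynomial time, with negligible error. The sampling reduction of C.1 now applies unchanged. $\square$

## Web Appendix D. Proof of Theorem 3

### D.1 A double well from a failure of Condition B

Let $(\phi,G)$ violate (1). By dominated convergence, the violation persists after multiplying $\phi$ by a constant slightly below one. We may thus assume $\sup\|\nabla^2\phi\|<\beta$. It also persists after multiplying $G$ by a wide smooth cutoff and mollifying, so we may assume $G\in C_c^\infty$.

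The function $\nabla G^T(\nabla^2\phi)^{-1}\nabla G$ is now continuous with compact support. Choose $\rho>0$ and a smooth function $H$, constant outside a compact set, such that
$$
H\ge\nabla G^T(\nabla^2\phi)^{-1}\nabla G+\rho,\qquad EH<\operatorname{Var}G,
$$
where the moments are taken under the law proportional to $e^{-\phi}\nu$.

For small $\tau>0$, let $\theta$ be smooth with $\theta(z)=z$ on $[-\tau,\tau]$, $|\theta|\le2\tau$, $|\theta'|\le1$ and $\theta''$ bounded. Let $\omega\ge0$ be smooth and convex, zero near the origin, with $\omega''$ equal to a large constant outside $[-\tau,\tau]$. Define
$$
\psi_0(t,z)=\phi(t)-\theta(z)G(t)+\tfrac12\theta(z)^2H(t)+\omega(z).
$$
Its Hessian is bounded, with blocks
$$
A=\nabla^2\phi+O(\tau),\qquad B=-\theta'(\nabla G-\theta\nabla H),\qquad D=\theta'^2H+\theta''(\theta H-G)+\omega'' .
$$
For small $\tau$, the matrix $A$ is uniformly positive definite and at most $\beta I$. When $|z|\le\tau$,
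$$
D-B^TA^{-1}B\ge\rho-O(\tau)\ge0 .
$$
When $|z|>\tau$, the same Schur complement is nonnegative if $\omega''$ is large enough. Thus $\psi_0$ is convex.

The function $\psi_0$ is also bounded below. Hence $\Phi_0(z)=-\log\int e^{-\psi_0(t,z)}\nu(dt)$ is continuous and bounded below, and
$$
\Phi_0''(0)=EH-\operatorname{Var}G<0 .
$$
Lemma 2 supplies a double well $\Phi$, and we form $\psi$ as in B.1. Since $G$, $H$, $\theta$ and $\theta'$ are bounded, there is $S\ge1$ such that $\partial_s\psi(t,s)$ has the sign of $s$ whenever $|s|>S$, for all $t$.

### D.2 Hiding a sign vector

Choose $w\in C^2(\mathbb R)$ with $0\le w''\le4$, such that $w=0$ on $(-\infty,1/4]$ and $w'=1$ on $[3/4,\infty)$. For $\sigma\in\{-1,1\}^m$, put
$$
\chi_\sigma(s)=-m\,w(\sigma^Ts/m).
$$
This function is $1$-Lipschitz in each coordinate, and its Hessian has norm at most $4$. Its minimum on the cube is attained at $\sigma$ and is at most $-m/4$.

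Let $f_\sigma$ and $s_\sigma$ be given by (6) with $\chi=\chi_\sigma$, and let $f_0$ and $s_0$ correspond to $\chi=0$. In each case $\mathcal E=\sum_j\Phi(s_j)+\lambda\chi$, so (9) holds. Apply Lemma 3 with $\eta=1/100$. By (15), for $m\ge2$, a weak sampler run on $f_\sigma$ satisfies
$$
\sigma^T\bar s_\sigma(\hat x)>m/4\tag{18}
$$
with probability at least $1/3$.

Suppose that $\sigma^Ts_0(x)<m/4$. Then $\chi_\sigma$ vanishes near $s_0(x)$. By convexity and the continuity of $s_0$, we have $s_\sigma=s_0$ and $f_\sigma=f_0$ near $x$. Moreover, $s_0(x)\in[-S,S]^m$ for every $x$. For uniformly random $\sigma$, Hoeffding's inequality gives
$$
P\{\sigma^Ts_0(x)\ge m/4\}\le e^{-m/(32S^2)},
$$
and the same bound holds for $\bar s_0(x)$.

Fix the internal randomness of an algorithm making at most $T$ queries, and run it on $f_0$. Apply the last bound to its queries and to its output. Except with probability $(T+2)e^{-m/(32S^2)}$, the run on $f_\sigma$ is identical and (18) fails. A weak sampler must therefore have
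$$
T+2\ge\tfrac13e^{m/(32S^2)}.
$$

For the marginal likelihood, (11) gives
$$
\log Z(f_\sigma)-\log Z(f_0)\ge(1/4-10\eta)\lambda n=0.15\,\lambda n .
$$
If $c\le0.07\lambda$, no single estimate is accurate for both functions. The two runs must then differ with probability at least $1/3$, which gives the same bound on $T$. Since $m=n/r$ with $r$ fixed, the theorem follows. $\square$

## Web Appendix E. Proof of Corollary 4

If $\pi$ is log-concave, then so is $\nu$. The Brascamp–Lieb inequality gives (1) with $\nu$ replaced by the smooth log-concave law $\nu*N(0,sI)$. After multiplication by $e^{-\phi}$, all the integrands are bounded and continuous. Letting $s\to0$ proves Condition B.

For the converse, suppose that $(b-a)\bar v(b)\le1$ for all $0<a<b$. Then $b\bar v(b)\le1$ for every $b$, and we show that $\pi$ is log-concave. Restricting to the affine hull of its support, we may assume that this hull is $\mathbb R^q$.

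Let $p_s$ be the density of $\pi*N(0,sI)$, put $b=1/s$, and define
$$
U_s(t)=-E\log p_s(t+\sqrt s\,\xi).
$$
Since $-\nabla^2\log p_s(t)=bI-b^2\Sigma_b(bt)$, the hypothesis makes $U_s$ convex. Jensen's inequality and the bound $-\nabla^2\log p_s\preceq bI$ give
$$
e^{-q/2}p_s\le e^{-U_s}\le p_{2s}.
$$
Along a sequence $s\to0$, the measures $e^{-U_s(t)}dt$ therefore converge weakly to a measure $\pi'$ with $e^{-q/2}\pi\le\pi'\le\pi$. Weak limits of log-concave measures are log-concave, and those with full-dimensional support have bounded densities (Borell, 1974). Hence $\pi'$ is log-concave and $\pi$ has a bounded density $p$.

Let $t$ be a Lebesgue point with $p(t)>0$. For every $\xi$, we have $p_s(t+\sqrt s\,\xi)\to p(t)$, and
$$
2^{-q/2}e^{-|\xi|^2}p_{s/2}(t)\le p_s(t+\sqrt s\,\xi)\le\|p\|_\infty .
$$
Dominated convergence gives $e^{-U_s(t)}\to p(t)$. By Fatou's lemma, $\pi'$ has mass at least one. Since $\pi'\le\pi$, the two measures coincide, so $\pi$ is log-concave. $\square$
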